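# Rauzy's recurrence conjecture and the bottom of the recurrence spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Rauzy's conjecture (1983) that the recurrence function of every aperiodic infinite word satisfies $\limsup R(n)/n\ge(5+\sqrt5)/2$, and we characterise equality. More strongly, every aperiodic word with $\limsup R(n)/n<(7+\sqrt5)/2$ is quasi-Sturmian, and this constant is optimal. We deduce a sharp Morse–Hedlund theorem for closed factors. We also extend Hurwitz's constant $\sqrt5$ from rotations to all infinite minimal subshifts.

## 1. Introduction

Alphabets are finite, *aperiodic* means not ultimately periodic, and $\varphi=(1+\sqrt5)/2$.

A word of length at least 2 is *closed* if some word, its *frontier*, occurs in it exactly twice, as a prefix and as a suffix. Closed factors are thus complete first returns. Parshina and Postic [14] showed that they detect periodicity: a word is aperiodic if and only if its number of closed factors of length $n$ is unbounded.

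Their criterion is qualitative. The quantitative question is how long aperiodicity forces first returns to be, and it goes back to Morse and Hedlund [11, 12]. For an infinite word $x$, let $p(n)$ be the number of factors of length $n$. Let $R(n)\le\infty$ be the least integer such that every factor of length $R(n)$ contains every factor of length $n$. The *recurrence quotient* is
$$\rho(x)=\limsup_{n\to\infty}R(n)/n .$$
If $x$ is uniformly recurrent, then $R(n)+1$ is the greatest length of a closed factor with a frontier of length $n$. Otherwise $\rho(x)=\infty$.

### Previous results

Morse and Hedlund proved that $\rho\ge2$ for aperiodic words. Their computation of $R$ for the Sturmian words of slope $[0;\alpha_1,\alpha_2,\dots]$ gives
$$\rho=2+\limsup_{k\to\infty}\,[\alpha_k;\alpha_{k-1},\dots,\alpha_1]\tag{1}$$
(see [12, 6]). The least Sturmian value is $(5+\sqrt5)/2$, attained by the Fibonacci word. Rauzy [15] conjectured that this is the minimum over all aperiodic words; see also [1, 7, 10].

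Allouche and Bousquet-Mélou [1] showed that an analogue of Rauzy's conjecture for prefixes is equivalent to a conjecture of Shallit. Cassaigne [5] refuted that analogue and found its correct constant, $(29-2\sqrt{10})/9\approx2.52$. For $\rho$ itself, the best general bound I know of is $\rho\ge3$, which I recall from Cassaigne's survey [7]; it is not used here. Cassaigne [6] also studied the set of Sturmian values of $\rho$ and asked about the values for general words [13, Question 2.1.97.2].

### New results

**Theorem A (Rauzy's conjecture).** Every aperiodic word $x$ satisfies $\rho(x)\ge(5+\sqrt5)/2$. Equality holds if and only if $x$ has the same factors as the image of the Fibonacci word under a nonerasing morphism. The three smallest values of $\rho$ on aperiodic words are
$$\frac{5+\sqrt5}{2}=3.618\ldots,\qquad 3+\sqrt2=4.414\ldots,\qquad 3+\frac{\sqrt{10}}2=4.581\ldots$$

This follows from a structure theorem. A word is *quasi-Sturmian* if $p(n+1)-p(n)=1$ for all large $n$.

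**Theorem B.**

1. If $x$ is aperiodic and $\rho(x)<(7+\sqrt5)/2=4.618\ldots$, then $x$ is quasi-Sturmian. It has the same factors as a morphic image of a Sturmian word $y$ with $\rho(y)=\rho(x)$.
2. There are uncountably many infinite minimal subshifts that are not quasi-Sturmian and have $\rho=(7+\sqrt5)/2$.

So below $(7+\sqrt5)/2$, the values of $\rho$ on all aperiodic words are exactly the numbers (1). This range extends beyond the first accumulation point of the spectrum (Section 5).

Let $\chi(x)$ be the limit superior of $|w|/|\text{frontier of }w|$ over the closed factors $w$ of $x$, as $|w|\to\infty$.

**Corollary C.** An infinite word $x$ is ultimately periodic if and only if $\chi(x)<(5+\sqrt5)/2$. The constant is optimal.

The method also applies to frequencies. For a minimal subshift $X$ with an invariant probability measure $\mu$, let $\varepsilon_n$ be the least measure of a nonempty cylinder of length $n$. Put
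$$\mathcal L(X,\mu)=\limsup_{n\to\infty}\frac1{n\varepsilon_n}.$$
Ferenczi [9] showed that for Sturmian subshifts $\mathcal L$ is the Lagrange constant of the slope. He found its minimum for three-interval exchanges and for Arnoux–Rauzy systems. Boshernitzan and Delecroix [3] found the minimum for exchanges of any number of intervals. We treat all subshifts.

**Theorem D.** If $X$ is an infinite minimal subshift, then $\mathcal L(X,\mu)\ge\sqrt5$. If $\mathcal L(X,\mu)<9/4$, then $X$ is quasi-Sturmian and $\mathcal L(X,\mu)=\sqrt5$.

The proofs use Rauzy graphs [15], Cassaigne's bispecial and singular factors [4, 7], Durand's derived sequences [8], and a count of return words due to Balková, Pelantová and Steiner [2].

## 2. Tools

An aperiodic word with $\rho<\infty$ is uniformly recurrent, so its factors are those of an infinite minimal two-sided subshift. From now on $X$ denotes such a subshift. None of its points is ultimately periodic.

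### Special factors

Let $d^-(w)$ and $d^+(w)$ be the numbers of one-letter left and right extensions of a factor $w$. It is *left special* if $d^-(w)\ge2$, *right special* if $d^+(w)\ge2$, and *bispecial* if both hold.

The *type* of an occurrence of $w$ is the pair formed by the letter before it and the letter after it. Let $t(w)$ be the number of types, and put
$$\Delta(w)=t(w)-d^-(w)-d^+(w)+1 .$$
Then $\Delta(w)=0$ unless $w$ is bispecial. Summing over the left extensions $\xi w$ of $w$ gives
$$\sum_\xi\bigl(d^+(\xi w)-1\bigr)=d^+(w)-1+\Delta(w).\tag{2}$$
Put $s(n)=p(n+1)-p(n)$. Then
$$s(n)=\sum_{|w|=n}(d^\pm(w)-1),\qquad s(n+1)-s(n)=\sum_{|w|=n}\Delta(w).\tag{3}$$

By the Morse–Hedlund theorem, $s(n)\ge1$ and $p(n)\ge n+1$. There are arbitrarily long bispecial factors: extend a left special factor to the right until it first becomes right special.

Call $n$ a *jump* if $s(n)=1$ and $s(n+1)\ge2$. Exactly one of the following holds:

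- **(I)** $X$ is quasi-Sturmian.
- **(II)** $s(n)\ge2$ for all large $n$.
- **(III)** There are infinitely many jumps.

### Return words

A *return word* to a factor $u$ is a word $r$ such that $ru$ is a factor that begins with $u$ and contains $u$ exactly twice. Let $\ell(n)$ be the greatest length of a return word to a factor of length $n$. Then $R(n)=\ell(n)+n-1$, so
$$\rho=1+\limsup \ell(n)/n .$$

Cut the points of $X$ at the start of every occurrence of $u$, and name each return word by a new letter. This gives the *derived subshift* $Y$, which is again infinite and minimal. Let $h$ be the morphism sending each new letter to its return word. We call $\|W\|=|h(W)|$ the *weight* of $W$. Occurrences of $W$ in $Y$ correspond exactly to occurrences of $h(W)u$ in $X$.

**Lemma 1.** If a factor $z$ has period $q$ and $|z|\ge R(m)$, then $p(m)\le q$.

*Proof.* The word $z$ contains all factors of length $m$, and it has at most $q$ distinct factors of any given length. ∎

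### Forks

Call $u$ a *fork* if it has exactly two return words $h(A),h(B)$, these end in different letters, and $h(A)u$ and $h(B)u$ differ in position $|u|+1$. For a fork we write
$$N=|u|+2,\qquad a=\|A\|,\qquad b=\|B\|,\qquad \sigma=a+b .$$
A *run* is a maximal block of equal letters.

**Lemma 2.** If $s(n)=1$ and $u$ is bispecial of length $n$, then $u$ is a fork and $\sigma=p(n+1)\ge N$. If $n$ is a jump, such a $u$ exists and has four types, and $AA,AB,BA,BB$ all occur in $Y$.

*Proof.* Consider the Rauzy graph whose vertices and edges are the factors of lengths $n$ and $n+1$. It is strongly connected. By (3), $u$ has indegree and outdegree 2, and every other vertex has indegree and outdegree 1. So the graph consists of two cycles meeting only at $u$. They give the two return words, and they have different first edges and different last edges.

If $n$ is a jump, (3) gives a factor $u$ of length $n$ with $\Delta(u)>0$. It is bispecial and has four types, which correspond to $AA,AB,BA,BB$. ∎

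**Lemma 3.** Let $u$ be a fork.

(a) For each factor $W=W_1\cdots W_k$ of $Y$ with $k\ge2$, there is a factor $\langle W\rangle$ of $X$ of length $N+\|W_2\cdots W_{k-1}\|$ whose occurrences correspond exactly to those of $W$, with a fixed offset.

(b) $p(N-1)\le\sigma$.

(c) Suppose all $A$-runs in $Y$ have length $e$. Then $u'=h(B)u$ is a fork. Its derived subshift is the derived subshift of $Y$ at $B$, with letters $A'$ and $B'$ standing for $B$ and $BA^e$. Moreover
$$N'=N+b,\qquad a'=b,\qquad b'=b+ea .$$
Occurrences of $A'$ correspond to those of $BB$, and occurrences of $A'A'$ to those of $BBB$.

*Proof.* (a) Take $h(W_2\cdots W_{k-1})u$ and extend it by one letter on each side inside $h(W)u$. Since $u$ is a fork, these two letters determine $W_1$ and $W_k$.

(b) A factor of length $|u|+1$ starts at one of the first $a$ positions of $h(A)u$ or one of the first $b$ positions of $h(B)u$, and it fits inside that word.

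(c) The only possible return words to $B$ in $Y$ are $B$ and $BA^e$. Both occur because $Y$ is infinite. The two conditions on letters for $u'$ follow from those for $u$, and the remaining statements are immediate. ∎

## 3. Case (II)

**Proposition 4.** In case (II), $\rho\ge4.62$. In particular $\rho>(7+\sqrt5)/2$.

*Proof.* Suppose $\rho<4.62$. We have $p(m)\ge2m-O(1)$. Two occurrences of a word $v$ at distance $d>0$ span a factor of length $|v|+d$ and period $d$. Apply Lemma 1 with $m=\lfloor(|v|+d)/4.62\rfloor$. It gives a constant $c_0\ge 0$ such that, for all such $v$ and $d$,
$$|v|\le1.31\,d+c_0.\tag{4}$$

Let $u$ be any factor of sufficiently large length $n$, with derived subshift $Y$. We claim:

- **(i)** Consecutive occurrences of $u$ of any given type are less than $3.62n$ apart.
- **(ii)** Every return word to $u$ is longer than $3n/4$.
- **(iii)** If a nonempty square $WW$ occurs in $Y$, then $\|W\|>3n$.
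- **(iv)** Any four distinct return words to $u$ have total length greater than $3.62n$.

Statement (i) holds because $\ell(n+2)<3.62n$. Statements (ii) and (iii) are (4) for $v=u$ and $v=h(W)u$.

For (iv), a return word shorter than $n$ is a prefix of $u$, so it is determined by its length. Write the lengths of these return words as $n-o_1,n-o_2,\dots$, where $n=o_0>o_1>o_2>\dots>0$. The prefix $v$ of $u$ of length $o_i$ is also a suffix of $u$. When two copies of $u$ overlap in $o_{i+1}$ letters, the suffix $v$ of the first and the prefix $v$ of the second are at distance $o_i-o_{i+1}$. By (4),
$$o_i\le\tfrac43(o_i-o_{i+1})+c_0 .$$
By induction, $o_i\le4^{-i}n+c_0$. So four distinct return words have total length at least $4n-n/3-4c_0>3.62n$.

**Step 1: $\Delta(u)\le0$ for every long $u$.**

By (i) and (ii), every type appears among any four consecutive occurrences of $u$. Hence $t(u)\le4$.

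Suppose $\Delta(u)>0$. Then $d^-(u)=d^+(u)=2$ and $t(u)=4$. The types of successive occurrences therefore repeat with period 4. By (i), any four consecutive return words have total length less than $3.62n$.

Fix a point of $X$, and let $r_i$ be the return word from occurrence $i$ to occurrence $i+1$. By (ii) and the bound just obtained, $|r_i|<3n$. So $r_i\ne r_{i+1}$ by (iii).

Suppose $r_i=r_{i+2}$. Then occurrences $i$ and $i+2$ have the same right letter $\eta$, and occurrences $i+1$ and $i+3$ have the same left letter $\xi$. One of these four occurrences has type $(\xi,\eta)$. Thus three of the four types share a left letter or share a right letter, which is impossible. So $r_i\ne r_{i+2}$.

By aperiodicity, $r_i\ne r_{i+3}$ for some $i$. Then $r_i,\dots,r_{i+3}$ are distinct, contradicting (iv).

**Step 2: reduction to three letters.**

By Step 1 and (3), $s$ is eventually constant, and $\Delta$ vanishes on all long factors. Fix a long bispecial factor $u$, of length $n$. It has at least three types, so any two consecutive occurrences miss some type. By (i),
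$$\text{any three consecutive return words have total length less than }3.62n.\tag{5}$$

If the eventual value of $s$ were at least 3, then (4) would hold with $0.54$ in place of $1.31$. Every return word would be longer than $1.8n$, contradicting (5). So the eventual value is 2.

We now count the factors of $Y$, as in [2]. Let $T_j$ be the finite set of factors that begin with $u$ and contain $u$ exactly $j$ times. For large $M$, every factor of length $M$ has exactly one suffix in $T_j$. Iterating (2) with $\Delta=0$ gives
$$\sum_{w\in T_j}(d^+(w)-1)=s(M)=2 .$$
Consider the tree of right extensions of $u$, stopped at the $(k+1)$st occurrence of $u$. Its internal vertices form $T_1\cup\dots\cup T_k$, so it has $1+2k$ leaves. The leaves correspond to the factors of $Y$ of length $k$. Thus $Y$ has three letters and five factors of length 2.

**Step 3: a contradiction.**

By (5) and (ii), factors of $Y$ of length at most 2 have weight less than $3n$. By (iii), their squares do not occur.

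Some word of two distinct letters does not occur in $Y$. Name the letters $A,B,C$ so that $CA$ does not occur. Cut a point of $Y$ before each $B$. The possible blocks are $BA$, $BC$ and $BAC$. The block $BA$ is always followed by the block $BC$, since $BABA$ does not occur. The block $BC$ is always preceded by the block $BA$, since $CBCB$ does not occur.

So the point is a concatenation of $E=BABC$ and $F=BAC$. Every binary word of length 4 contains a square, so this concatenation contains $VV$ for some $V\in\{E,F,EF,FE\}$. Both $E$ and $F$ begin with $BA$ and end with $C$. Hence $CVVBA$ occurs, and $h(CVBA)u$ occurs twice at distance $\|V\|$.

Each letter appears at most three times in $V$, so
$$|h(CVBA)u|=\|V\|+\|ABC\|+n\ge\tfrac43\|V\|+n .$$
For $n>c_0$ this contradicts (4). ∎

## 4. Case (III)

Put $\kappa=\varphi+2$. Then $\kappa+1=(7+\sqrt5)/2$, $\kappa-1=\varphi^2$ and $\kappa-2=\varphi$.

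**Proposition 5.** In case (III), $\rho\ge\kappa+1$.

*Proof.* Suppose $\rho<\kappa+1$. We first record two estimates that hold for every sufficiently long fork.

By Lemma 3(a), every return word $V$ to a factor $W_1\cdots W_k$ of $Y$, with $k\ge2$, satisfies
$$\|V\|<\kappa\,\bigl(N+\|W_2\cdots W_{k-1}\|\bigr).\tag{6}$$

Next, suppose $B^j$ occurs in $Y$. Then $h(B^j)u$ has period $b$ and length $N-2+jb$. Fix $\rho'$ with $\rho<\rho'<\kappa+1$, and apply Lemma 1 with $m=\lfloor(N-2+jb)/\rho'\rfloor$. We obtain an integer $m$ with
$$m>\frac{N+jb}{\kappa+1}\qquad\text{and}\qquad p(m)\le b.\tag{7}$$
Since $m<p(m)$, it follows that
$$BB\text{ occurs}\ \Rightarrow\ b>N/\varphi^2,\qquad BBB\text{ occurs}\ \Rightarrow\ b>N/\varphi.\tag{8}$$
The same statements hold for $A$.

Let $n'<n$ be two large consecutive jumps, with forks $u'$ and $u$. Primes refer to $u'$. By Lemma 2 and (8),
$$\sigma\ge N,\qquad a,b>N/\varphi^2,\qquad a',b'>N'/\varphi^2 .$$

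**Step 1: neither $AAA$ nor $BBB$ occurs in $Y$.**

We first show that $N>\varphi N'$. The word $u'$ is the only left special and the only right special factor of its length. So $u$ begins and ends with $u'$, and $u=h'(W)u'$ for a nonempty factor $W$ of $Y'$.

If $|W|\ge2$, then $\|W\|>2N'/\varphi^2>N'/\varphi$. If $W$ is a letter, the four types of $u$ show that $WWW$ occurs in $Y'$, so $\|W\|>N'/\varphi$ by (8). In both cases $N=N'+\|W\|>\varphi N'$.

Now suppose, by symmetry, that $BBB$ occurs. Take $m$ from (7) with $j=3$. Since $b>N/\varphi$ and $(1+3/\varphi)/(\kappa+1)=1/\varphi$, we have $m>N/\varphi>n'$. Also $m\le n$, because $p(m)\le b<p(n+1)$. There is no jump strictly between $n'$ and $n$, which leaves two cases.

If $s(m)=1$, then $s=1$ on $[m,n]$. Hence
$$a+b=p(n+1)=p(m)+n+1-m<b+N-N/\varphi .$$
This says $a<N/\varphi^2$, a contradiction.

If $s(m)\ge2$, then $s\ge2$ on $[n'+1,m]$. Hence
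$$b\ge p(m)\ge p(n'+1)+2(m-n'-1)\ge2m-n' .$$
It follows that
$$n'>\frac{2(N+3b)}{\kappa+1}-b>\frac N\varphi,$$
because the middle expression increases with $b$ and equals $N/\varphi$ at $b=N/\varphi$. This contradicts $N>\varphi N'$.

**Step 2: the arrangement of the runs.**

Fix a point $y\in Y$ and number its runs consecutively by $\mathbb Z$. The distance between two runs is the difference of their numbers. By Step 1, each run is *short* (length 1) or *long* (length 2). Both letters have long runs.

*Claim 1. No two short runs are at distance 2.*

A return word to $AA$ that contains $j$ runs of $B$, of which $k$ are long, has weight $a+j\sigma+kb$. By (6) this is less than $4\sigma$. So either $j\le2$, or $j=3$ and $k=0$. The same holds with the letters exchanged.

Two short $A$-runs at distance 2 give a return word to $AA$ with $j\ge3$, and hence three successive short $B$-runs. These give a return word to $BB$ containing at least four $A$-runs, which is impossible. The argument for $B$-runs is symmetric.

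*Claim 2. Successive short runs of the same letter are at distance 4 or 6.*

Short $A$-runs correspond to occurrences of $BAB$. Suppose two successive ones are at distance at least 8. By Claim 1, the corresponding return word to $BAB$ has weight at least
$$7a+6b=(7-\kappa)\sigma+\kappa a+\varphi^2b>(8-\kappa)N+\kappa a>\kappa(N+a).$$
This contradicts (6). The argument for $B$ is symmetric.

*Claim 3. Only one letter has short runs.*

Suppose both letters do. By minimality, short runs of each letter occur infinitely often in both directions.

Assume first that no two short runs are adjacent. By Claim 2, every short run then has short runs of the other letter at distance exactly 3 on both sides. So exactly every third run is short, and $y$ is periodic. This is a contradiction.

We may therefore assume, after renaming the letters, that a short $B$-run $i$ is followed by a short $A$-run $i+1$. Such pairs correspond to occurrences of $ABAB$. By (6), return words to $ABAB$ and to $AABB$ have weight less than
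$$\kappa(N+\sigma)\le2\kappa\sigma<8\sigma.\tag{9}$$

Let the next short $B$-run be $i+g$ and the next short $A$-run be $i+1+g'$, where $g,g'\in\{4,6\}$. Let the next occurrence of $ABAB$ correspond to the runs $i+G$ and $i+G+1$.

Suppose $g\ne g'$. Then $G$ is a sum of 4's and 6's in two ways, one starting with 4 and one with 6. Hence $G\ge10$. Among the runs $i,\dots,i+G-1$, each letter has $G/2$ runs, of which at most $\lfloor G/4\rfloor$ are short. The return word therefore has weight at least $(G-\lfloor G/4\rfloor)\sigma\ge8\sigma$, contradicting (9).

So $g=g'$ at every such pair. From run $i$ onwards, $y$ is then a concatenation of
$$S=BABBAA\qquad\text{and}\qquad S'=BABBAABBAA .$$
Both occur infinitely often, by aperiodicity. In this concatenation, $AABB$ occurs once in each $S'$ and nowhere else. So it has a return word of weight at least $\|S\|+\|S'\|=8\sigma$. This contradicts (9) and proves Claim 3.

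**Step 3: from here on, only Fibonacci steps are possible.**

By Claim 3 we may assume that all $A$-runs are long. Lemma 3(c) with $e=2$ gives a fork $u_0$ whose letters $A_0,B_0$ stand for $B,BAA$. Its parameters are
$$N_0=N+b,\qquad a_0=b,\qquad b_0=b+2a .$$
As long as $A_kA_k$ does not occur in the derived subshift $Y_k$ of $u_k$, Lemma 3(c) with $e=1$ gives a further fork $u_{k+1}$, with
$$N_{k+1}=N_k+b_k,\qquad a_{k+1}=b_k,\qquad b_{k+1}=a_k+b_k .$$

The number $c=a_k+b_k-N_k$ does not depend on $k$, and $c=a+\sigma-N\ge a$. Also
$$b=c+N-2a<c+(\varphi^2-2)a<2c .$$
Put $\delta_k=b_k-\varphi a_k$. Then $\delta_0=2a-b/\varphi$ and $\delta_{k+1}=-\delta_k/\varphi$, so $|\delta_k|\le2c$. Consequently
$$3a_k+4b_k-\kappa N_k=\varphi^{-2}\delta_k+\kappa c>0.\tag{10}$$

We show that $A_kA_k$ never occurs in $Y_k$. For $k=0$, it would give $BBB$ in $Y$. For $k=1$, it would give $B_0^3$ in $Y_0$ and hence $(BAA)^3$ in $Y$, contradicting Claim 1.

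Suppose the statement holds up to $k+1$ and fails at $k+2$. Then $B_{k+1}^3$ occurs in $Y_{k+1}$. So some return word to $A_{k+1}$ has weight at least
$$a_{k+1}+3b_{k+1}=3a_k+4b_k .$$
It corresponds to a return word to $B_kB_k$ in $Y_k$, whose weight is less than $\kappa N_k$ by (6). This contradicts (10).

Thus all the forks $u_k$ exist. By Lemma 3(b), $p(N_k-1)\le N_k+c$ for all $k$. The nondecreasing sequence $p(m)-m$ is therefore bounded. So $s(m)=1$ for all large $m$, contradicting (III). ∎

## 5. Case (I), and the proofs of Theorem B(1), Theorem A and Corollary C

**Lemma 6.** If $X$ is quasi-Sturmian, it has a Sturmian derived subshift $Y$. Moreover $\rho(X)=\rho(Y)$, and $\mathcal L(X,\mu)=\mathcal L(Y,\nu)$, where $\nu$ is the unique invariant probability measure on $Y$.

*Proof.* Choose a bispecial factor $u$ such that $s(n)=1$ for all $n\ge|u|$. By Lemma 2 it is a fork.

Let $W$ and $W'$ be right special factors of $Y$ of equal length. Then $h(W)u$ and $h(W')u$ are right special in $X$, so one is a suffix of the other. Both begin with $u$ and contain it equally often, so $W=W'$. Thus the binary aperiodic subshift $Y$ has one right special factor of each length. It is Sturmian.

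Sturmian words are balanced [12], so $\|W\|=\lambda|W|+O(1)$ for factors $W$ of $Y$, where $\lambda=a\nu[A]+b\nu[B]$. Hence a long factor of $X$ of length $n$ is contained in some $h(W)u$ and contains some $h(W')u$, with $|W|$ and $|W'|$ both equal to $n/\lambda+O(1)$. This gives
$$R_X(n)\le\lambda R_Y\bigl(n/\lambda+O(1)\bigr)+O(1).\tag{11}$$
Conversely, if $h(V)u$ contains $h(W)u$, then $V$ contains $W$. So $\lambda R_Y(k)\le R_X(\lambda k+O(1))+O(1)$. Therefore $\rho(X)=\rho(Y)$.

The measure that $\mu$ induces on $Y$ must be $\nu$, and Kac's formula gives $\mu[h(W)u]=\nu[W]/\lambda$. Hence
$$\lambda\,\varepsilon_n(X)\ge\varepsilon_{n/\lambda+O(1)}(Y),\qquad \varepsilon_k(Y)\ge\lambda\,\varepsilon_{\lambda k+O(1)}(X).$$
So the two values of $\mathcal L$ agree. ∎

**Proof of Theorem B(1).** Propositions 4 and 5 exclude cases (II) and (III). Apply Lemma 6. ∎

**Proof of Theorem A.** By Theorem B(1), the smallest values of $\rho$ are found from (1). Put $\beta_k=[\alpha_k;\dots,\alpha_1]$ and $L=\limsup\beta_k$.

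- If $\alpha_k=1$ eventually, then $L=\varphi$.
- If $\alpha_k=2$ eventually, then $L=1+\sqrt2$.
- If $\alpha_k\ge3$ infinitely often, then $L\ge3$.
- Otherwise $(\alpha_{k-1},\alpha_k)=(1,2)$ infinitely often. For these $k$,
$$\beta_k=[2;1,\beta_{k-2}]\ge[2;1,1,\beta_{k-3}].$$
The last expression decreases in $\beta_{k-3}$, so $L\ge[2;1,1,L]=2+\frac{L+1}{2L+1}$. Thus $L\ge1+\sqrt{10}/2$, with equality for the period $(1,1,2)$.

This gives the three smallest values.

If $\rho(x)=2+\varphi$, the Sturmian word in Theorem B(1) has $\alpha_k=1$ eventually. By the standard construction of Sturmian words from their partial quotients, it has the same factors as a nonerasing morphic image of the Fibonacci word. Hence so does $x$.

Conversely, the proof of (11) applies to any nonerasing morphic image of a Sturmian word. So an aperiodic image of the Fibonacci word has $\rho\le2+\varphi$, and equality follows. ∎

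The periods $(1,1,2,\dots,2)$, with an increasing number of 2's, give distinct values of (1) that tend to $2+[2;1,1,2,2,2,\dots]=6-\sqrt2=4.585\ldots$ This justifies the statement that Theorem B reaches beyond the first accumulation point.

**Proof of Corollary C.** Suppose $x=vz^\omega$, and let $w$ be a closed factor with frontier $f$. Then $|w|-|f|\le|v|+|z|$. Otherwise the final occurrence of $f$, moved $|z|$ places to the left, would be a third occurrence. So $\chi(x)=1$.

Now let $x$ be aperiodic. If some recurrent factor occurs with unbounded gaps, then $\chi(x)=\infty$. Otherwise the recurrent factors of $x$ are the factors of a minimal subshift $X$.

This $X$ is infinite. Indeed, from some position on, all factors of $x$ of length $q+1$ are recurrent, so a period $q$ of $X$ would be an eventual period of $x$.

For each return word $r$ to $u$, the word $ru$ is closed with frontier $u$. Hence $\chi(x)\ge\rho(X)\ge(5+\sqrt5)/2$. For uniformly recurrent words $\chi=\rho$, so the Fibonacci word gives equality. ∎

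**Remark.** Counting closed factors behaves differently. Let $x=\prod_{k\ge1}0^{4^k}1$. Its closed factors with at most one 1 have the form $0^i$ or $0^i10^i$.

Consider a closed factor with at least two 1's. Its frontier is not a power of 0, because the runs of 0 grow. The frontier cannot contain two 1's, because such a word occurs only once in $x$. So the frontier is $0^i10^j$, which occurs again at the next 1. The closed factor is therefore $0^i10^{4^k}10^j$ with $i,j\le4^k$.

Hence $x$ has at most two closed factors of each length in the intervals $[3\cdot4^k+3,\,4^{k+1}]$. Their union is piecewise syndetic, so Question 2 of [14] has a negative answer.

## 6. The threshold is optimal: proof of Theorem B(2)

For $e\in\{1,2\}$, let $\tau_e$ be the morphism $A\mapsto B$, $B\mapsto BA^e$. Choose a sequence $(e_k)_{k\ge0}$ in $\{1,2\}$ with infinitely many 2's, such that the gaps between successive 2's tend to infinity. Let $Y_k$ be the subshift generated by
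$$\lim_{j\to\infty}\tau_{e_k}\tau_{e_{k+1}}\cdots\tau_{e_j}(B),$$
and put $X=Y_0$.

A product of two of these morphisms sends each letter to a word containing both letters. So every $Y_k$ is minimal and contains both letters. All $A$-runs in $Y_k$ have length $e_k$, and $Y_{k+1}$ is the derived subshift of $Y_k$ at $B$.

Each $Y_k$ is infinite, since otherwise the least periods of $Y_k,Y_{k+1},\dots$ would decrease forever. Also $X$ determines $(e_k)$, so we obtain uncountably many subshifts.

The empty word $u_0$ is a fork of $X$, with $a_0=b_0=1$ and $N_0=2$. Lemma 3(c) gives forks $u_k$ with derived subshifts $Y_k$, morphisms $h_k$, and
$$N_{k+1}=N_k+b_k,\qquad a_{k+1}=b_k,\qquad b_{k+1}=b_k+e_ka_k .$$
When $e_k=2$, the fork $u_k$ has four types, so $s(|u_k|+1)\ge2$. Hence $X$ is not quasi-Sturmian, and $\rho(X)\ge\kappa+1$ by Theorem B(1). It remains to prove $\limsup\ell(n)/n\le\kappa$.

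**Reduction to singular factors.** Following Cassaigne, call a factor $\xi v\eta$, with $\xi,\eta$ letters, *singular* if $\xi v$ is right special and $v\eta$ is left special. A nonsingular factor $\xi v\eta$ has the same return lengths as $\xi v$ or $v\eta$. So every factor has the same return lengths as a letter or a singular factor that it contains.

Let $\xi v\eta$ be singular. Take the largest $k$ such that $v$ begins and ends with $u_k$. Then $v=h_k(V)u_k$, and $\xi v\eta=\langle ZVZ'\rangle$ for a singular factor $ZVZ'$ of $Y_k$.

Suppose the bispecial word $V$ contains $B$. Since all $A$-runs have equal length, $V$ begins and ends with $B$. This contradicts the maximality of $k$.

So $V$ is empty, or $V=A$ and $e_k=2$. The second case is impossible, since neither $AA$ nor $BA$ is then right special. Thus every singular factor is $\langle ZZ'\rangle$ at some level $k$, and has length $N_k$. If $e_k=1$, then $A$ is not special, so $ZZ'=BB$.

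**Return lengths.** Occurrences of $BB$ in $Y_k$ correspond to occurrences of $A$ in $Y_{k+1}$. The $B$-runs of $Y_{k+1}$ have length at most $1+e_{k+2}$. So return words to $BB$ have weight at most
$$M_k=a_{k+1}+(1+e_{k+2})\,b_{k+1}.$$
If $e_k=2$ and $k$ is large, then $e_{k+1}=1$. Return words to $AA$, $AB$ and $BA$ then have weight at most $2a_k+2b_k\le M_k$. It therefore suffices to show that $\limsup M_k/N_k\le\kappa$.

Put $\sigma_k=a_k+b_k$ and $c_k=\sigma_k-N_k$. Then
$$1\le b_k/a_k\le3,\qquad 0\le c_k<\sigma_k,\qquad c_{k+1}=c_k+(e_k-1)a_k .$$
During a stretch of 1's, $c_k$ is constant, $\sigma_k$ grows geometrically, and $b_k/a_k$ approaches $\varphi$. So $b_k/a_k\to\varphi$ and $c_k/\sigma_k\to0$ along the indices with $e_k=2$ or $e_{k+2}=2$.

Along the indices with $e_k=2$,
$$\frac{c_{k+1}}{\sigma_{k+1}}=\frac{c_k+a_k}{2\sigma_k}\to\frac1{2\varphi^2}<\frac15 .$$
At all other steps $c_k/\sigma_k$ does not increase. Hence $N_k>\frac45\sigma_k$ for all large $k$. There are now three cases for large $k$.

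- If $e_{k+2}=2$, then $M_k=3a_k+4b_k$, and $M_k/N_k\to3+1/\varphi=\kappa$.
- If $e_k=2$, then $M_k=4a_k+3b_k$, and $M_k/N_k\to3+1/\varphi^2<\kappa$.
- Otherwise $M_k=2a_k+3b_k\le\frac{11}4\sigma_k<\frac{55}{16}N_k<\kappa N_k$.

Therefore $\rho(X)=\kappa+1$. ∎

## 7. Hurwitz's constant: proof of Theorem D

Suppose $\mathcal L(X,\mu)<K<9/4$. Then $\mu[w]\ge1/(K|w|)$ for all long factors $w$. We exclude cases (II) and (III).

**Case (II).** Let $H_n=-\sum_{|w|=n}\mu[w]\log\mu[w]$, with natural logarithms. For large $n$ we have $H_n\le\log(Kn)$.

Suppose the right extensions of a factor of length $n$ have measures $\mu_1,\dots,\mu_d$. That factor contributes
$$\sum_i\mu_i\log\frac{\mu_1+\dots+\mu_d}{\mu_i}$$
to $H_{n+1}-H_n$. This expression is nondecreasing in each $\mu_i$. So it is at least $\varepsilon_{n+1}\,d\log d\ge2(d-1)\varepsilon_{n+1}\log2$.

As $s(n)\ge2$, we obtain
$$H_{n+1}-H_n\ge\frac{4\log2}{K(n+1)} .$$
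Summing over $n$ gives $K\ge4\log2>9/4$, a contradiction.

**Case (III).** Take the fork $u$ at a large jump $n$. Put $\bar a=a/N$, $\bar b=b/N$ and $\bar\sigma=\sigma/N\ge1$. For a factor $W$ of $Y$, put $f(W)=KN\mu[h(W)u]$. Kac's formula and Lemma 3(a) give
$$K=\bar af(A)+\bar bf(B),\qquad f(W_1\cdots W_k)\ge\frac1{1+\|W_2\cdots W_{k-1}\|/N}\quad(k\ge2).$$
Let $F=f(AB)=f(BA)$. Each of $F,f(AA),f(BB)$ is at least 1. So $f(A),f(B)\ge2$, and $\bar\sigma<9/8$.

By aperiodicity some letter, say $A$, has runs of different lengths. Let $i$ be the least of these lengths. Both $BA^iB$ and $A^{i+1}B$ occur, so
$$F\ge\frac2{1+i\bar a}.$$
Counting letters run by run gives $f(A)=iF+f(A^{i+1})$. Also $f(B)=F+f(BB)$. Therefore
$$K\ge(i\bar a+\bar b)F+\bar b+\bar af(A^{i+1}).\tag{12}$$

*Suppose $i\ge2$.* Assume first that $\bar a\ge1/3$. For $i=2$, (12) gives $K\ge2\bar\sigma+\bar a/(1+\bar a)\ge9/4$. For $i\ge3$, it gives $K\ge2\bar\sigma+\bar a>9/4$. If instead $\bar a<1/3$, then $\bar b\ge1-\bar a>2/3$, and
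$$K\ge2\Bigl(1-\frac{\bar a}{1+i\bar a}\Bigr)+\bar b>\frac85+\frac23>\frac94 .$$
Each case is a contradiction.

*Suppose $i=1$.* By (12), $K\ge\bar\sigma(F+1)$. So $F<5/4$, and hence $\bar a>3/5$.

If $AAA$ did not occur, we would have $F=f(AA)+f(BAB)\ge1+1/(1+\bar a)>5/4$. So $AAA$ occurs, and $f(AA)=f(AAA)+f(AAB)\ge2/(1+\bar a)$. Now (12) gives
$$K\ge\frac{2(\bar\sigma+\bar a)}{1+\bar a}+\bar b\ge2+\bar b .$$
Thus $b<N/4$. Also $c:=\sigma-N<N/8$.

We show that a short word detects the letter $A$. Call a position $j$ of a point $x\in X$ a *break* if $x_j\ne x_{j-b}$. Suppose consecutive occurrences of $u$ occupy $[1,n]$ and $[q+1,q+n]$. Assign the positions $[n+1,n+q]$ to that return.

A return $B$ has no break, because $h(B)u$ has period $b$. In a return $A$, position $n+1$ is a break, because $u$ is a fork. Its positions beyond $a+b$ are not breaks, because the second copy of $u$ has period $b$. So all breaks of this return lie among its first $c+2$ positions.

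Let $v$ be the word of length $\lfloor2N/5\rfloor$ that ends at position $n+1$ of $h(A)u$. For large $N$ we have $|v|\ge b+c+3$. In any occurrence of $v$, the last position is therefore a break and the preceding $c+2$ positions are not. So that last position is the first break of a return $A$.

Hence $\mu[v]=\mu[h(A)u]$, and $f(A)\ge5/2$. This gives $K\ge2\bar\sigma+\bar a/2>9/4$, a contradiction.

**Conclusion.** The subshift $X$ is quasi-Sturmian. By Lemma 6 and [9, Theorem 2.1], $\mathcal L(X,\mu)$ is the Lagrange constant of an irrational number. By Hurwitz's theorem, such a constant equals $\sqrt5$ or is at least $2\sqrt2$. Since $\sqrt5<9/4<2\sqrt2$, both assertions of Theorem D follow. ∎
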